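\documentclass[journal,onecolumn,11pt]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb,amsthm,enumerate}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Cor}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{example}{Example}

\newcommand{\gf}{{\mathbb F}}
\newcommand{\PP}{{\mathbb P}^1}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Sw}{Sw}
\DeclareMathOperator{\fix}{fix}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Exceptional Rational Functions of Large Degree and Permutation Polynomials of the Form $x^rh\left(x^{q-1}\right)$ over $\gf_{q^2}$}
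\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
When $q$ is large compared with $r$ and $\deg h$, every permutation polynomial $x^rh(x^{q-1})$ of $\gf_{q^2}$ comes from an exceptional rational function. Guralnick, M\"uller and Saxl classified the analogous functions over number fields and left the case of finite fields open. In this paper we classify, by their monodromy, the indecomposable exceptional rational functions over finite fields of any characteristic $p$ whose degree exceeds an absolute constant and is not a power of $p$. Wild ramification is allowed. Apart from one series of groups $\PSL_2(s)$ in characteristics $2$ and $3$, which already occurs for polynomials, the Galois closure is a rational, elliptic, Hermitian or Suzuki curve. In particular, if the degree is prime to $p$, then the function comes from a power map, a Dickson polynomial or an isogeny of elliptic curves. Moreover, we construct two new infinite families of exceptional rational functions, with unitary and Suzuki monodromy groups.
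\end{abstract}

\section{Introduction}

Let $q$ be a power of a prime $p$. A \emph{permutation polynomial} of $\gf_q$ is a polynomial which induces a bijection of this field. Such polynomials are used in coding theory, cryptography and design theory, and a large part of the recent literature concerns those of the form $x^rh(x^{q-1})$ over $\gf_{q^2}$. Its starting point is the following criterion, in which $\mu_{q+1}$ is the group of $(q+1)$-th roots of unity and $\bar h$ is obtained by raising the coefficients of $h$ to the $q$-th power.

\begin{Lemma}\cite{Zieve}, \cite[Section 2]{DZquad}\label{criterion}
Let $0\ne h\in\gf_{q^2}[x]$ and $r>0$, and assume that $g(x)=x^r\bar h(1/x)/h(x)$ is not constant. Let $\nu\in\gf_{q^2}(x)$ be a function of degree one mapping $\mu_{q+1}$ onto $\PP(\gf_q)$. Then $R=\nu\circ g\circ\nu^{-1}$ lies in $\gf_q(x)$, and $x^rh(x^{q-1})$ permutes $\gf_{q^2}$ if and only if
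\begin{enumerate}[(1)]
\item $\gcd(r,q-1)=1$ and $h$ has no root in $\mu_{q+1}$; and
\item $R$ permutes $\PP(\gf_q)$.
\end{enumerate}
\end{Lemma}

Li, Qu and Wang \cite{LQW} looked for a common explanation of the examples obtained in this way. For arbitrary $h\in\gf_q[x]$ they reduced the permutation property of $g$ to that of a rational function on about half of $\gf_q$, and they derived many old and new examples from this reduction. The question behind their work is which rational functions can occur at all.

A function $R\in\gf_q(x)$ is \emph{exceptional} if it permutes $\PP(\gf_{q^m})$ for infinitely many $m$. An exceptional function permutes $\PP(\gf_q)$, and the converse holds when $q\ge4(\deg R)^4$ \cite{GTZ}. Furthermore, a composition is exceptional if and only if each of its factors is; see \cite{DZlow}. So for large $q$ the question is the classification of the exceptional functions which are \emph{indecomposable}, that is, are not compositions of two functions of smaller degree in $\gf_q(x)$.

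For polynomials, the basic result is due to Fried, Guralnick and Saxl \cite{FGS}. An indecomposable exceptional polynomial whose degree is not a power of $p$ comes from a power or a Dickson polynomial, unless $p\in\{2,3\}$ and the degree is $s(s-1)/2$ for an odd power $s$ of $p$. Examples of the last kind were found in \cite{Mu,CM,LZ}, and they were classified in \cite{GZ,GRZ}. For rational functions, Fried \cite{Fried} found further examples coming from elliptic curves. Guralnick, M\"uller and Saxl \cite{GMS} then solved the corresponding problem over number fields, and in \cite[Section 2.8]{GMS} they proposed to obtain a result like that of \cite{FGS} for rational functions over finite fields. Two tools are missing there: a rational function need not have a totally ramified point, and a wildly ramified cover has no description by branch cycles. The known results concern particular degrees \cite{DZlow,TF}, a wild family of Ding and Zieve \cite{DZnew}, and the functions whose Galois closure is assumed to have genus zero or one, which were recently classified by Fan \cite{Fan0,Fan1}.

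In this paper we prove the proposed analogue of \cite{FGS} in every characteristic, for all degrees above an absolute constant (Theorem \ref{main}). Outside the two situations set aside in \cite{FGS}, the Galois closure has genus at most one or is a Hermitian or a Suzuki curve. The last two possibilities do occur (Theorem \ref{families}).

Our method is to estimate the ratio $\kappa=(2g_Z-2)/|G|$ from both sides, where $Z$ is the Galois closure, $g_Z$ is its genus and $G$ is the geometric monodromy group. Upper bounds come from an exact equidistribution property of the ramification of a rational function. The main lower bound is a Hurwitz inequality which holds in spite of wild ramification, with a constant that is polynomial in the dimension of a representation of $G$ in characteristic different from $p$. Together they leave only groups of Lie type in characteristic $p$, and these are treated with their Borel subgroups and characters. The classification of finite simple groups enters through the quoted results.

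The paper is arranged as follows. Section II states the main theorem and proves the bounds for $\kappa$. Sections III and IV prove the main theorem when the socle of the arithmetic monodromy group is abelian and nonabelian, respectively. Section V constructs the new families and compares the list with known results. Section VI concludes.

\section{A method of determining exceptional rational functions}

All curves are smooth, projective and irreducible over $\overline{\gf}_q$. Let $R\in\gf_q(x)$ be separable of degree $n\ge2$, let $y$ be transcendental, and let $\Omega$ be the set of roots of $R(x)=y$. The Galois groups $A$ and $G$ of this equation over $\gf_q(y)$ and $\overline{\gf}_q(y)$ are the arithmetic and geometric monodromy groups. Let $M$ be a point stabilizer in $G$, and let $Z$ be the curve of the splitting field over $\overline{\gf}_q(y)$. Then $R$ is, over $\overline{\gf}_q$, the map $Z/M\to Z/G$.

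The following facts are standard \cite{FGS,GMS,DZlow}. The group $G$ is transitive and normal in $A$, and $A/G$ is cyclic. The function $R$ is indecomposable if and only if $A$ is primitive. It is exceptional if and only if the following two equivalent conditions hold:
\begin{enumerate}[(E1)]
\item the diagonal is the only common orbit of $A$ and $G$ on $\Omega\times\Omega$;
\item every element of a coset generating $A/G$ has exactly one fixed point.
\end{enumerate}
An inseparable indecomposable function has degree $p$, so it will not concern us.

For a power $s$ of $p$, the \emph{Hermitian curve} $\mathcal H_s$ is $x_1^{s+1}+x_2^{s+1}+x_3^{s+1}=0$. It has genus $s(s-1)/2$, and automorphism group $\PGU_3(s)$ if $s>2$. For an odd power $s\ge8$ of $p=2$, the \emph{Suzuki curve} $\mathcal S_s$ is given by $y^s+y=x^{\sqrt{s/2}}(x^s+x)$. It has genus $\sqrt{s/2}\,(s-1)$ and automorphism group $\Sz(s)$; see \cite{HKT}. Our main result reads as follows.

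\begin{Th}\label{main}
There is an absolute constant $n_0$ with the following property. Let $R\in\gf_q(x)$ be indecomposable and exceptional of degree $n>n_0$, where $n$ is not a power of $p$. Then one of the following holds, with $s$ a power of $p$:
\begin{enumerate}[(i)]
\item $Z$ has genus $0$ or $1$;
\item $Z\cong\mathcal H_s$ and $G$ is $\PSU_3(s)$ or $\PGU_3(s)$, where either $s=s_0^5$ and $M=G\cap\PGU_3(s_0)$, or $p=2$ and $M$ is the stabilizer of a self-polar triangle;
\item $p=2$, $Z\cong\mathcal S_s$ and $G=\Sz(s)$, where either $s=s_0^3$ and $M=\Sz(s_0)$, or $M$ is the normalizer of a Sylow $5$-subgroup;
\item $p\in\{2,3\}$, $s$ is an odd power of $p$, $n=s(s-1)/2$, and $G$ has socle $\PSL_2(s)$.
\end{enumerate}
\end{Th}

\begin{Cor}\label{coprime}
Let $R\in\gf_q(x)$ be indecomposable and exceptional of degree $n>n_0$ with $p\nmid n$. Then there is a prime $\ell$ such that, up to composition with functions of degree one over $\overline{\gf}_q$, the function $R$ is $x^\ell$, or the Dickson polynomial $D_\ell(x,1)$, or a map $E/M\to E'/M$ induced by an isogeny $E\to E'$ of elliptic curves of degree $\ell$ or $\ell^2$.
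\end{Cor}

In the proofs, the symbols $O$ and $o$ refer to a sequence of examples of growing size, in which $p$ and $q$ may vary. All implied constants are absolute.

\subsection{Upper bounds}

Let a finite group $G$ act faithfully on a curve $Z$. For $1\ne\gamma\in G$, let $F(\gamma)\ge0$ be the number of fixed points of $\gamma$ on $Z$, counted with multiplicity. Let $\chi$ be the character of $G$ on $H^1(Z,\mathbb Q_\ell)$, where $\ell\ne p$. Then $F(\gamma)=2-\chi(\gamma)$, and the fixed space of a subgroup $K$ on $H^1$ has dimension $2g_{Z/K}$. Put
$$\kappa=\frac{2g_Z-2}{|G|},\qquad w(\gamma)=\frac{F(\gamma)}{|G|}.$$
Sums involving $F$ or $w$ always omit the identity. We write $\fix(\gamma)$ for the number of fixed points of $\gamma$ on $\Omega$.

\begin{Lemma}\label{count}
Let $G$ also act faithfully and transitively on a set $\Omega$ of size $n\ge2$ with point stabilizer $M$, and assume that $Z/M$ has genus $0$. Then for $a,b\in\Omega$,
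\begin{equation}\label{equi}
\sum_{\gamma a=b}w(\gamma)=\begin{cases}2/n&\text{if }a\ne b,\\ 2/n+\kappa&\text{if }a=b.\end{cases}
\end{equation}
Consequently $\sum_\gamma w(\gamma)=2+\kappa$, $\sum_\gamma w(\gamma)\fix(\gamma)=2+\kappa n$, and
\begin{equation}\label{crude}
F(\gamma)\le\min\{2|M|,\,(2+\kappa)|C_G(\gamma)|\},\qquad 2g_Z-2\le\sum_{\gamma\in M}F(\gamma)\le2|M|^2.
\end{equation}
\end{Lemma}

\begin{proof}
The sum of the elements of a point stabilizer acts as zero on $H^1$. Hence $\chi$ has sum zero on each of its cosets, which gives (\ref{equi}). The next two identities follow by summation. Each $\gamma\ne1$ moves a point, so $w(\gamma)\le2/n$. Also $w(\gamma)|\gamma^G|\le2+\kappa$, since $w$ is a class function. The last inequalities follow from the case $a=b$.
\end{proof}

In a product action, an element with many fixed points also moves many points by a small distance. This gives the next bound.

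\begin{Lemma}\label{product}
In Lemma \ref{count}, let $\Omega=\Delta^t$ and $G\le A_1\wr S_t$, where $t\ge2$ and $A_1$ is a permutation group on $\Delta$. Put $D=|\Delta|$, and assume that each nonidentity element of $A_1$ has at most $\epsilon D$ fixed points, where $0<\epsilon\le2/3$. Then
$$\kappa\le3t^2D^{1-t},\qquad\text{and}\qquad \kappa\le\frac{12\epsilon}{D}+\frac{2|A_1|}{D^3}\quad\text{if }t=2.$$
\end{Lemma}

\begin{proof}
Let $n_j(\gamma)$ be the number of $a\in\Omega$ such that $a$ and $\gamma a$ differ in exactly $j$ coordinates. By (\ref{equi}),
$$\sum_\gamma w(\gamma)n_j(\gamma)=2\binom tj(D-1)^j\qquad(j\ge1).$$
Let $\gamma\ne1$ have a fixed point. Each cycle of $\gamma$ on the coordinates has a cycle product in $A_1$.

Suppose first that some cycle product is nontrivial, with $\phi\le\epsilon D$ fixed points. Choose one coordinate in this cycle freely and transport it around the cycle by $\gamma$. Then $\phi$ choices produce no disagreement in this cycle, and $D-\phi$ choices produce exactly one. Hence $\fix(\gamma)\le3\epsilon n_1(\gamma)$. These elements contribute at most $6\epsilon tD$ to $\sum w(\gamma)\fix(\gamma)=2+\kappa n$.

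Otherwise, $\gamma$ has a cycle of length at least two. Changing one prescribed coordinate of a fixed point in this cycle shows that $n_2(\gamma)\ge(D-1)\fix(\gamma)$. These elements contribute at most $t(t-1)D$, and the first bound follows. If $t=2$, there are at most $|A_1|$ of them, each with $\fix(\gamma)=D$ and $w(\gamma)\le2/D^2$. This gives the second bound.
\end{proof}

\subsection{A lower bound}

We first need a lemma on $p$-groups.

\begin{Lemma}\label{pgroup}
Let $P$ be a finite $p$-group, and let $\alpha$ be an automorphism of order prime to $p$ which fixes a faithful irreducible character $\psi$. Then $\alpha$ has order at most $\psi(1)^2$.
\end{Lemma}

\begin{proof}
We use induction on $\psi(1)$. The center $C$ of $P$ is cyclic and centralized by $\alpha$, so we may assume $P\ne C$. Let $K/C$ be a minimal nontrivial $\alpha$-invariant subgroup of the center of $P/C$. It is elementary abelian, say of order $p^c$. With $P_1=C_P(K)$, the commutator is a perfect pairing between $P/P_1$ and $K/C$. Thus $\beta=\alpha^{p^c-1}$ is trivial on $K/C$ and on $P/P_1$, and $P=P_1C_P(\beta)$ by coprime action.

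Let $\psi_1$ be an irreducible constituent of $\psi|_{P_1}$. By minimality, the center of $K$ is $K$ or $C$. In the first case $\psi$ is induced from $\psi_1$, so $\psi(1)=p^c\psi_1(1)$. In the second case $P$ is the central product of $K$ and $P_1$, so $\psi(1)=p^{c/2}\psi_1(1)$.

The $p$-group $C_P(\beta)$ is transitive on the conjugates of $\psi_1$. So the $\beta$-orbits on them have a common length dividing a power of $p$, and $\beta$ fixes $\psi_1$. By induction, $\beta^k$ is trivial on $P_1/\ker\psi_1$ for some $1\le k\le\psi_1(1)^2$. Conjugating by $C_P(\beta)$, we see that $\beta^k$ is trivial on $P_1$, and hence on $P$. So $\alpha$ has order at most $p^c\psi_1(1)^2\le\psi(1)^2$.
\end{proof}

The idea of controlling wild ramification by a representation of bounded dimension in another characteristic is due to Guralnick \cite{Gur}. We need polynomial dependence on the dimension. The reduction to two branch points below follows Stichtenoth \cite{Sti}, and the use of $\End(V)$ is borrowed from Katz's index of rigidity \cite{KatzR}.

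\begin{Th}\label{hurwitz}
Let a finite group $G$ act faithfully on a curve $Z$ of genus at least $2$ in characteristic $p$. Assume that $G$ has a representation of dimension $d\ge1$, over a field of characteristic different from $p$, whose kernel has order prime to $p$. Then $\kappa\ge1/(200d^5)$.
\end{Th}

\begin{proof}
Suppose that $\kappa<1/(200d^5)$. We may take the field of the representation to be $\overline{\gf}_\ell$ or $\overline{\mathbb Q}_\ell$, with $\ell\ne p$.

\emph{(1) The branch points.} The curve $Z/G$ has genus $0$, since otherwise $\kappa\ge1/2$. For a branch point with inertia group $I$ and lower ramification groups $I_i$, put $e=|I|$ and $S=\sum_{i\ge1}(|I_i|-1)$. By the Riemann--Hurwitz formula, $2+\kappa$ is the sum of the numbers $1+(S-1)/e$ over the branch points. If always $S\le1$, then Hurwitz's classical computation gives $\kappa\ge1/42$. So we may fix a branch point with $S\ge2$.

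Write $I=P\rtimes\langle\tau\rangle$ with $P=I_1$. Let $I^v$ be the upper ramification groups, $u$ the largest jump, and $N=I^u$. Then
$$\frac Se=u-J,\qquad\text{where}\qquad J=\int_0^u\frac{dv}{|I^v|}\le\frac u{|N|}\le\frac u2 .$$
For an $I$-module $W$, the Swan conductor $\Sw(W)=\int_0^\infty\codim W^{I^v}dv$ is an integer \cite[Chapter 1]{KatzG}. Choose a $G$-composition factor $V$ of our representation on which $N$ is nontrivial, and put $m=\dim V\le d$. As an $I$-module, $V=V^N\oplus[N,V]$, and $\Sw([N,V])=u\dim[N,V]$. Therefore $u\ge1/d$ and $(S-1)/e\ge1/(4d)$.

It follows that the other branch points contribute less than $1$ to $2+\kappa$. So there is at most one of them, and it is tame. Let $\tau_0$ generate its inertia group and have order $e_0$, with $\tau_0=1$ if there is no such point. Then $\kappa=(S-1)/e-1/e_0$, whence $e_0\le5d$ and $1/e\le e_0\kappa$. Putting $\theta=\kappa+1/e$, we have
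\begin{equation}\label{theta}
u-J=\frac1{e_0}+\theta,\qquad 0<\theta\le6d\kappa .
\end{equation}
The number $|P|(u-J)$ is the Swan conductor of the permutation module on $I/\langle\tau\rangle$. Thus $|P|e_0\theta$ is a positive integer, and $|P|\ge1/(30d^2\kappa)>4d^2$.

\emph{(2) The first jump.} Let $v_0$ be the smallest positive upper jump, so that $I^v=P$ for $0<v\le v_0$. We claim that $v_0\ge d^{-2}$. If $j$ is the corresponding lower jump, then $v_0=j/|\tau|$. The group $P/I_{j+1}$ embeds in $\overline{\gf}_q$, with $\tau$ acting as the $j$-th power of a primitive $|\tau|$-th root of unity \cite[Chapter IV]{Serre}. So $\tau$ has order at least $1/v_0$ on some $I$-chief factor of $P$.

The group $P$ is faithful on the sum of the $I$-composition factors of our representation. Hence this chief factor also occurs in the image of $P$ on one of them. Let $\psi_1,\dots,\psi_b$ be the distinct irreducible characters of $P$ occurring there. They are permuted cyclically by $\tau$. By Lemma \ref{pgroup} applied to $\tau^b$, the order of $\tau$ on this image of $P$ is at most $b\psi_1(1)^2\le d^2$. This proves the claim.

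\emph{(3) The Euler characteristic.} Let $E=\End(V)$. Its invariants and coinvariants under $G$ have dimension one. The Grothendieck--Ogg--Shafarevich formula \cite{Ray} therefore shows that the sum of $\codim E^{I}+\Sw(E)$ over all branch points is at least $2m^2-2$. In our situation this reads
\begin{equation}\label{GOS}
\dim E^{\tau_0}+\dim E^I+\int_0^u\dim E^{I^v}\,dv\le um^2+2 .
\end{equation}
The minimal polynomial of $\tau_0$ has degree at most $e_0$. By the Jordan form, $\dim E^{\tau_0}=\sum_{i=1}^{e_0}m_i^2$ for nonnegative integers $m_i$ with sum $m$. For $v>0$, the group $I^v$ spans a semisimple subalgebra of $E$. If this algebra has dimension $a_v$, then $\dim E^{I^v}\ge m^2/a_v$ by the Cauchy--Schwarz inequality.

{\bfseries Case I: $V^N\ne0$.} Here $\dim E^I\ge2$, $\dim E^{\tau_0}\ge m^2/e_0$ and $\dim E^{I^v}\ge m^2/|I^v|$. For $v\le v_0$ the last bound can be increased by $1/2$, because $|P|>4d^2$ and $\dim E^P\ge1$. So (\ref{theta}) and (\ref{GOS}) give $v_0/2\le m^2\theta$.

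{\bfseries Case II: $V^N=0$.} Here $k=um=\Sw(V)$ is an integer, and $c=ke_0-m$ is a positive integer because $u>1/e_0$. From $\sum(k-m_i)^2\ge\sum(k-m_i)=c$ we get
$$\dim E^{\tau_0}\ge c+km-kc .$$
The sum of the elements of $N$ annihilates $V$. Hence $a_v\le|I^v|(1-1/|N|)\le|I^v|(1-J/u)$ for $0<v\le u$. For $v\le v_0$ the resulting lower bound on $\dim E^{I^v}$ is at most $2m^2/|P|<1/2$, so it can again be increased by $1/2$. Using (\ref{theta}), we obtain
$$\int_0^u\dim E^{I^v}dv-\frac{v_0}2\ \ge\ \frac{m^2uJ}{u-J}=km\left(\frac{ue_0}{1+e_0\theta}-1\right)\ \ge\ kc-(ke_0)^2\theta .$$
Since $\dim E^I\ge1$ and $c\ge1$, inequality (\ref{GOS}) gives $v_0/2\le(ke_0)^2\theta$. Moreover, $ke_0\le2m(u-J)e_0\le3d$.

In both cases $v_0\le18d^2\theta\le108d^3\kappa<d^{-2}$, which contradicts part (2).
\end{proof}

\section{The case where the socle is abelian}

In this section $\Omega=V=\gf_\ell^d$ for a prime $\ell\ne p$. We write $A=V\rtimes A_0$ and $G=V\rtimes M$, where $A_0\le\GL(V)$ is irreducible. By (E1), no $M$-orbit on $V\setminus\{0\}$ is invariant under $A_0$. We use the following known result.

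\begin{Lemma}\cite{HLS}, \cite[Section 7]{GS}\label{HLS}
There is an absolute constant $c_0>0$ with the following property. Let $K$ be a finite quasisimple absolutely irreducible linear group on a space $V_1$ of dimension $m$. If $\dim(x-1)V_1<c_0\sqrt m$ for some $1\ne x\in K$, then $K$ is a classical group on its natural module or an alternating group on its fully deleted permutation module.
\end{Lemma}

\begin{Th}\label{affine}
Let $R$ be separable, indecomposable and exceptional, and let $A$ have an abelian socle of order $n=\ell^d$ with $\ell\ne p$. If $n$ is sufficiently large, then $g_Z\le1$.
\end{Th}

\begin{proof}
Suppose that $g_Z\ge2$. The linear action of $G$ on $V$ has kernel $V$, so Theorem \ref{hurwitz} gives
\begin{equation}\label{afflow}
\kappa\ge1/(200(\log_2n)^5).
\end{equation}
If $A_0$ permuted transitively the summands of a decomposition $V=V_1\oplus\dots\oplus V_t$ with $t\ge2$, then Lemma \ref{product}, with $A_1$ the affine group of $V_1$, would give $\kappa\le3(\log_2n)^2n^{-1/2}$. Hence $A_0$ is a primitive linear group, and $V$ is homogeneous under each of its normal subgroups. In particular, each abelian normal subgroup of $A_0$ is cyclic and semiregular on $V\setminus\{0\}$.

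\emph{(1) Elements with large fixed spaces.} For $x\in A_0$ put $c(x)=|(x-1)V|$, so that $c([x,y])\le c(x)^2$ for all $y\in A_0$. Put $\Theta=(\log_2n)^6$, and let $\mathcal B$ be the union of the spaces $(x-1)V$ over all $1\ne x\in M$ with $c(x)\le\Theta$. If $1\ne\gamma\in G$ and $\fix(\gamma)\ge n/\Theta$, then $\gamma a-a\in\mathcal B\setminus\{0\}$ for each of the $n-\fix(\gamma)\ge\fix(\gamma)$ points $a$ moved by $\gamma$. By (\ref{equi}), these elements contribute at most $2|\mathcal B|$ to $\sum w(\gamma)\fix(\gamma)$. Hence $\kappa n\le2|\mathcal B|+(2+\kappa)n/\Theta$, and (\ref{afflow}) gives
\begin{equation}\label{Bbig}
|\mathcal B|\ge n/\Theta .
\end{equation}
In particular, there is $1\ne x\in M$ with $c(x)\le\Theta$.

\emph{(2) A normal quasisimple subgroup.} Let $Q$ be a normal subgroup of $A_0$ of prime power order. Its characteristic abelian subgroups are cyclic, so by P.~Hall's theorem its derived subgroup is cyclic. Thus the center and the derived subgroup of $Q$ are semiregular, and $c(y)\ge\sqrt n$ for all $1\ne y\in Q$.

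It follows that $x$ centralizes the Fitting subgroup of $A_0$ and does not lie in its center. The generalized Fitting subgroup contains its own centralizer, so $x$ does not centralize the product $L$ of the components of $A_0$. The center of $L$ is semiregular. Taking commutators first with $L$ and then with a component, we find a component $K$ and an element $1\ne x'\in K$ with $c(x')\le\Theta^4$. Since $A_0/M$ is cyclic, $K\le M$.

As $L=KC_L(K)$, the $K$-module $V$ is homogeneous. Write $V=V_1\otimes_{\gf_s}W$, where $V_1$ is irreducible, $\gf_s=\End_K(V_1)$ and $K$ is trivial on $W$. From now on dimensions are taken over $\gf_s$, and $m=\dim V_1$. Then $n=|W|^m$ and $c(x')=|W|^{\dim(x'-1)V_1}$. So $m\to\infty$, and $\log\Theta$, $\log|W|$ and $\dim(x'-1)V_1$ are all $O(\log m)$. Any other component lies in $\GL(W)$, so its absolutely irreducible constituents have dimension less than $m$. Hence $K$ is normal in $A_0$. Every element of $A_0$ is therefore a tensor product of semilinear maps of $V_1$ and $W$, the first of which normalizes $K$. We now apply Lemma \ref{HLS}.

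{\bfseries Case I: $K$ is classical.} Identify $V$ with $\mathrm{Hom}(W^*,V_1)$. Consider the injective maps with totally singular image, or all injective maps if $K=\mathrm{SL}(V_1)$. Since $\dim W=o(m)$, they form a single nonempty $K$-orbit by Witt's lemma. This orbit is invariant under $A_0$, contrary to (E1).

{\bfseries Case II: $K$ is alternating} of degree $m'\le m+2$. Then $s=\ell$ and $A_0\le S_{m'}\times\GL(W)$, and $V$ is a section of $W^{m'}$ of codimension at most $2\dim W$. If the permutation part of $y\in A_0$ moves $j$ letters, then $c(y)\ge|W|^{j/2-2}$. So $c(y)\le\Theta$ forces $j=O(\log m)$, and there are only $\exp(O(\log^2m))$ such elements $y$. Since $n\ge2^m$, this contradicts (\ref{Bbig}).
\end{proof}

\section{The case where the socle is nonabelian}

We recall the part of the group-theoretic classification of Guralnick, M\"uller and Saxl that we need. We also use freely that $|\Out(T)|=O(\log|T|)$ for a nonabelian simple group $T$.

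\begin{Lemma}\cite[Theorem 1.5]{GMS}\label{list}
Let $A_1$ be a primitive almost simple group with socle $T$, and let $M_0$ be a point stabilizer in $T$. Assume that, for some $\beta\in A_1$, every element of $\beta T$ has exactly one fixed point. Then $T$ is of Lie type over a field $\gf_s$, and one of the following holds:
\begin{enumerate}[(a)]
\item $M_0$ is the subfield subgroup of the same type over $\gf_{s_0}$, where $s=s_0^b$ with $b\ge3$ odd, and $b=3$ only if $T$ is $\PSL_2(3^a)$, $\Sz(2^a)$ or $\Symp_4(2^a)$;
\item $T=\PSL_2(s)$ with $s$ an odd square, and $M_0$ is dihedral of order $s-1$;
\item $T=\PSL_2(s)$ with $s$ an odd power of $2$ or $3$, and $M_0$ is dihedral of index $s(s-1)/2$;
\item $T=\Sz(s)$ and $M_0$ is the normalizer of a Sylow $5$-subgroup, or $T=\PSU_3(s)$ with $s$ even and $M_0$ is the stabilizer of a self-polar triangle.
\end{enumerate}
\end{Lemma}

In all these cases $|M_0|\le|T|^{1/3+o(1)}$.

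\subsection{The case of one simple factor}

\begin{Prop}\label{simple}
Let $(T,M_0)$ be as in Lemma \ref{list}, with $s$ a power of $p$ and $|T|$ sufficiently large. Let $T\le G\le\Aut(T)$, and let $M\le G$ satisfy $G=TM$ and $M\cap T=M_0$. Assume that $G$ acts faithfully on a curve $Z$ with $g_Z\ge2$ and $g_{Z/M}=0$. Then one of the following holds:
\begin{enumerate}[(1)]
\item $(Z,G,M)$ is as in Theorem \ref{main}(ii) or (iii);
\item $(T,M_0)$ is as in Lemma \ref{list}(c);
\item $T=\PSL_2(s)$ with $s$ odd, $G\ge\PGL_2(s)$, and we are in case (b), or in case (a) with $b=3$.
\end{enumerate}
\end{Prop}

\begin{proof}
Assume that (2) and (3) fail. Let $U$ be a Sylow $p$-subgroup of $T$ and $B=N_T(U)$. Note that $\kappa=o(1)$ by (\ref{crude}).

\emph{Step 1: we show that $g_Z=o(|B|)$.}

{\bfseries Case I:} (a) with $b\ge5$, or (d). In the first case $|M|\le|T|^{1/5+o(1)}$ and $|B|\ge|T|^{1/2-o(1)}$. In (d), the orders of $M$ and $B$ are $s^{1+o(1)}$ and $s^{3+o(1)}$ for $\Sz(s)$, and $s^{2+o(1)}$ and $s^{5+o(1)}$ for $\PSU_3(s)$. So the bound $2g_Z-2\le2|M|^2$ suffices.

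{\bfseries Case II:} $b=3$ and $T$ is $\Sz(s)$ or $\Symp_4(s)$. Let $\phi$ be the special endomorphism of $\mathbf G=\Symp_4(\overline{\gf}_2)$ whose square is the Frobenius map. For some $m$ we have $T=\mathbf G^{\phi^m}$, $M_0=\mathbf G^{\phi^{m/3}}$ and $M\le M_0\rtimes\langle\phi\rangle$. With $Q=2^m$, the groups $M$ and $B$ have orders $Q^{5/3+o(1)}$ and $Q^{3+o(1)}$.

Let $\gamma\in M$ have order $j$ modulo $T$, and put $\delta=\dim C_{\mathbf G}(\gamma^j)\in\{2,4,6,10\}$. Some generator of $\langle\gamma\rangle$ lies in $\phi^{m/j}T$. Shintani descent \cite{DM} is a bijection from the $T$-classes in this coset to the classes of $\mathbf G^{\phi^{m/j}}$. It preserves centralizers and sends an element to a $\mathbf G$-conjugate of its $j$-th power. Hence $|C_T(\gamma)|=O(Q^{\delta/(2j)})$. This is $O(Q^{5/4})$ except in three situations.
\begin{itemize}
\item $j=1$ and $\delta\ge4$. The nonregular elements have codimension $3$ in $\mathbf G$, and $M_0$ contains $O(Q^{7/6})$ of them.
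\item $j=2$ and $\delta\ge6$. By Shintani descent for $M_0$, the proportion of such elements in $\phi^{m/2}M_0$ equals that of the root elements and the identity in $\mathbf G^{\phi^{m/6}}$. This proportion is $O(Q^{-1/2})$, giving $O(Q^{7/6})$ elements.
\item $j=3$ and $\gamma^3=1$. Then $\gamma=\phi^{\pm m/3}y$ with $y\in M_0$ and $y^3=1$. Such a $y$ is nonregular, so again there are $O(Q^{7/6})$ elements.
\end{itemize}
We use $F(\gamma)\le2|M|$ for these elements and $F(\gamma)\le3|C_G(\gamma)|$ for the others. Then (\ref{crude}) gives $g_Z\le Q^{5/3+5/4+o(1)}=o(|B|)$.

{\bfseries Case III:} $T=\PSL_2(s)$, in case (b) or with $b=3$. Here $s$ is odd, $G\cap\PGL_2(s)=T$, and $g_Z\le s^{2+o(1)}$ by (\ref{crude}). For each character $\lambda\ne1$ of a cyclic subgroup of order $(s+1)/2$, let $\rho_\lambda$ be the cuspidal character of $T$ of degree $s-1$. On nonidentity unipotent, split and nonsplit elements it takes the values $-1$, $0$ and $-\lambda-\bar\lambda$, respectively. It is irreducible unless $\lambda^2=1$, when it is the sum of two complex conjugate characters. The sum of $\rho_\lambda$ over $M_0$ equals $s-1$ in case (b), and is at least $s_0^3-s_0^2-s_0(s_0-1)^2/2>0$ if $b=3$. Therefore
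\begin{equation}\label{cuspfix}
\text{every cuspidal representation of $T$ has a nonzero $M_0$-fixed vector.}
\end{equation}
Suppose that an irreducible $\rho_\lambda$ occurs in $\chi|_T$ and has trivial stabilizer in $G/T$. Then the induced representation of $G$ occurs in $\chi$. It has an $M$-fixed vector by (\ref{cuspfix}), contrary to $g_{Z/M}=0$. A nontrivial stabilizer forces $\lambda^{p^i\pm1}=1$ for some proper subfield $\gf_{p^i}$ of $\gf_s$. Hence only $O(\sqrt s)$ distinct cuspidal characters occur in $\chi|_T$.

If $\rho$ is some $\rho_\lambda$ or the Steinberg character, then $|\rho(\gamma)|\le2$ for $\gamma\ne1$, and so
$$\langle\chi|_T,\rho\rangle=\frac1{|T|}\Big((2g_Z-2)\rho(1)-\sum_{\gamma\in T}F(\gamma)\overline{\rho(\gamma)}\Big)\le s^{o(1)} .$$
Let $z,z'$ represent the two nontrivial unipotent classes. For irreducible $\rho$, the number $\rho(z)+\rho(z')$ is at least $-2$ if $\rho$ is cuspidal, is $0$ for the Steinberg character, and is at least $1$ otherwise. Since $F\ge0$, we have $\chi(z)+\chi(z')\le4$. So $\chi|_T$ has at most $s^{1/2+o(1)}$ constituents, counted with multiplicity. Thus $g_Z\le s^{3/2+o(1)}=o(|B|)$.

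\emph{Step 2: the curve $Z/U$.} The abelian group $B/U$ has order prime to $p$ and acts faithfully on $Z/U$. If $g_{Z/U}\ge2$, then Hurwitz's bound gives $g_Z-1\ge|U|(g_{Z/U}-1)\ge|B|/84$. If $g_{Z/U}=1$, then $Z\to Z/U$ has a branch point. Its orbit under $B/U$ has at least $|B/U|/6$ points, so $2g_Z-2\ge|B|/12$. Both conclusions contradict Step 1. Hence $Z/U$ is rational, and $N_G(U)/U$ embeds in $\PGL_2(\overline{\gf}_q)$.

In particular, $B/U$ is cyclic or of order $4$. Since $s\ge8$, this forces $T$ to be $\PSL_2(s)$, $\PSU_3(s)$, $\Sz(s)$ or ${}^2G_2(s)$. Then $B/U$ is cyclic of large order, and $N_G(U)$ can only centralize or invert it. A field automorphism of prime order does neither. As $G=TN_G(U)$, it follows that $G$ is $T$, $\PGL_2(s)$ or $\PGU_3(s)$.

Furthermore, $U$ has no fixed vector on $H^1$. So every irreducible constituent $\rho$ of $\chi$ is cuspidal. It has no $M$-fixed vector, whence
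\begin{equation}\label{Xi}
\rho(1)\le\Xi:=\sum_{1\ne\gamma\in M}|\rho(\gamma)| .
\end{equation}

\emph{Step 3: the four types.} The degrees and values below are read from the character tables \cite{Ward,Suzuki,Ennola,SF}.

Let $T=\PSL_2(s)$. In Case III we now have $G=T$, contrary to (\ref{cuspfix}). If $b\ge5$, then $\rho(1)\ge(s-1)/2$, while $|\rho|$ is at most $2$ on nonidentity semisimple elements and at most $\sqrt s$ on nonidentity unipotent elements. So $\Xi=O(s_0^3+s_0^2\sqrt s)=o(s)$, contrary to (\ref{Xi}).

Let $T={}^2G_2(s)$, so that $b\ge5$. Cuspidal degrees are at least a constant times $s^{5/2}$. The involutions and the central elements of order $3$ of Sylow $3$-subgroups have centralizers of order at most $s^3$, and $M$ contains $O(s_0^4)$ of them. The other $O(s_0^5)$ elements of order $3$ in $M$ have centralizers of order $2s^2$. All remaining nonidentity elements have centralizers of order $O(s)$. From $|\rho(\gamma)|^2\le|C_T(\gamma)|$ we get $\Xi=O(s_0^4s^{3/2}+s_0^5s+s_0^7s^{1/2})=O(s^{23/10})$, contrary to (\ref{Xi}).

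Let $T=\Sz(s)$. There are two complex conjugate cuspidal characters $\omega,\bar\omega$ of degree $\sqrt{s/2}\,(s-1)$, and the other cuspidal degrees are asymptotic to $s^2$. Away from the identity, cuspidal characters are $O(1)$ on elements of odd order and $O(\sqrt s)$ on $2$-elements. In case (a) this gives $\Xi=O(s_0^5+s_0^4\sqrt s)$, which is $o(s^{3/2})$ for $b\ge5$ and $o(s^2)$ for $b=3$. In case (d) it gives $\Xi=O(s^{3/2})$. Hence $b=3$ in case (a), and in both cases $\chi=k(\omega+\bar\omega)$ for some $k\ge1$. On elements of order $s+\sqrt{2s}+1$ we have $F=2-2k$. So $k=1$ and $g_Z=\sqrt{s/2}\,(s-1)$.

Let $T=\PSU_3(s)$. It has one cuspidal character $\omega$ of degree $s^2-s$. A cuspidal character of $G$ either extends $\omega$ or has degree at least a constant times $s^3$. It is $O(s)$ on nonidentity unipotent elements and homologies, and $O(1)$ on all other nonidentity elements. In case (a) this gives $\Xi=O(s_0^8+s_0^6s)$, which is $o(s^2)$ for $b\ge7$ and $o(s^3)$ for $b=5$. In case (d) the group $M$ contains $O(s)$ unipotent elements and homologies, so $\Xi=O(s^2)$. Hence $b=5$ in case (a), and in both cases $\chi|_T=k\omega$. On regular elements of the torus of order $(s+1)^2/\gcd(3,s+1)$ we have $F=2-2k$. So $k=1$ and $g_Z=s(s-1)/2$.

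In the last two cases $|T|>8g_Z^3$. By Henn's theorem \cite[Theorem 11.127]{HKT}, a curve of genus $g\ge2$ with more than $8g^3$ automorphisms is hyperelliptic, Hermitian or a Suzuki curve. Our $T$ does not embed in $\PGL_2(\overline{\gf}_q)$, so $Z$ is not hyperelliptic. The value of the genus now gives $Z\cong\mathcal S_s$ and $Z\cong\mathcal H_s$, respectively.
\end{proof}

\subsection{The general case}

Let $d(T)$ be the least degree of a nontrivial complex representation of a nonabelian simple group $T$.

\begin{Lemma}\label{two}
If $T^k$ acts faithfully on a curve $Z$ and $k\ge2$, then
$$\frac{2g_Z-2}{|T|^k}\ge\frac{d(T)-4}{2|T|}.$$
\end{Lemma}

\begin{proof}
Dividing by $k-2$ factors and using the Riemann--Hurwitz formula, we may assume $k=2$. Let $Z_1$ be the quotient of $Z$ by the second factor. The first factor acts faithfully on $Z_1$, so $g_{Z_1}\ne1$. If $g_{Z_1}\ge2$, it also acts faithfully on $H^1(Z_1)$, and $2g_Z-2\ge|T|(d(T)-2)$. If $g_{Z_1}=0$, the branch locus of $Z\to Z_1$ is nonempty and invariant under the first factor. This factor fixes no point, since point stabilizers are solvable. So there are more than $d(T)$ branch points, and $2g_Z-2\ge|T|(d(T)/2-2)$.
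\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume that $g_Z\ge2$ and that $n$ is large. By Theorem \ref{affine}, the socle of $A$ is $T^k$ with $T$ nonabelian simple. It lies in $G$, since $A/G$ is cyclic.

\emph{(1) The type of the action.} By (E2), a regular normal subgroup of $A$ would have a fixed-point-free automorphism, and would be solvable by \cite{Rowley}. So there is none. The O'Nan--Scott theorem \cite{LPS} now gives $\Omega=\Delta^t$ and $A\le A_1\wr S_t$, where $t\ge1$ and $A_1$ is primitive on $\Delta$, of almost simple or simple diagonal type. Put $D=|\Delta|$.

Suppose that $A_1$ is almost simple, and let $\sigma$ generate $A$ modulo $G$. Every element of $\sigma T^t$ has exactly one fixed point, and hence so does each of its cycle products. The cycle product at the first coordinate runs through a full coset of $T$ in $A_1$. Thus Lemma \ref{list} applies to $A_1$.

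Suppose that $t=1$ and $A$ is of diagonal type, so that $\Omega$ is the set of cosets of the diagonal in $T^k$. By \cite[Lemma 12.1]{FGS}, $T$ has a class of involutions invariant under $\Aut(T)$. Consider the cosets of the tuples with one entry in this class and all other entries $1$. They form a set invariant under the point stabilizer of $A$. This set is a single $M$-orbit if $k=2$, or if $G$ is transitive on the $k$ factors, and both possibilities contradict (E1). Since $A$ is primitive on the factors, we conclude that $k\ge3$ and that $G$ normalizes each factor. So $|M|\le|\Aut(T)|$ and $n=|T|^{k-1}$, and (\ref{crude}) gives
\begin{equation}\label{diag}
\kappa\le2|M|/n\le2|\Out(T)|\,|T|^{2-k}.
\end{equation}

\emph{(2) The simple group.} By \cite[Theorem 2]{LS}, a nonidentity element of a primitive group fixes at most two thirds of the points, unless the socle is a power of an alternating group acting on tuples of subsets. Our $A_1$ is not of this kind, so Lemma \ref{product} applies when $t\ge2$. Together with (\ref{crude}) and (\ref{diag}) for $t=1$, it shows that $\kappa\le n^{-1/3}$ in every case. By Theorem \ref{hurwitz}, a faithful representation of $G$ in characteristic different from $p$ has dimension at least $n^{1/15}/3$.

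Now $G\le\Aut(T)\wr S_k$, and $k$ and $\log|T|$ are $O(\log n)$. The group $G$ has a faithful complex representation of dimension $k|T|$, so $|T|\to\infty$. Then $n\ge|T|^{k/2}$, and the same representation shows that $k$ is bounded. If $T$ is alternating, or of Lie type in characteristic different from $p$, then $\Aut(T)$ has a faithful representation of dimension $O(\log^2|T|)$ in characteristic different from $p$. Indeed, one takes the permutation module, or induces the adjoint module from the group of inner-diagonal automorphisms. This is impossible by the previous paragraph. Hence $T$ is of Lie type in characteristic $p$.

\emph{(3) The case $k\ge2$.} The bounds of Landazuri and Seitz \cite{LaS} imply $d(T)\to\infty$ and $|\Out(T)|\le d(T)^{o(1)}$. Since $|G:T^k|\le k!\,|\Out(T)|^k$, Lemma \ref{two} gives
\begin{equation}\label{low}
\kappa|T|\ge d(T)^{1-o(1)}.
\end{equation}
If $A_1$ is of diagonal type, this contradicts (\ref{diag}) when $t=1$, and Lemma \ref{product} when $t\ge2$, because $D\ge|T|$.

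So let $A_1$ be almost simple and $t=k\ge2$. We pass to one coordinate by comparing permutation characters, as in \cite{Gur}. Let $G_1$ be the stabilizer in $G$ of the first coordinate, let $K_1$ be the stabilizer in $G_1$ of a point of $\Delta$, and let $1+\psi$ be the character of $G_1$ on $\Delta$. The functions on $\Omega$ which depend on one coordinate and have mean zero show that $\mathrm{Ind}_{G_1}^G\psi$ is contained in the permutation character of $\Omega$. The latter is orthogonal to $\chi$, so $Z/K_1$ and $Z/G_1$ have the same genus. If this genus were positive, then $Z/K_1\to Z/G_1$ would be an unramified cover of a curve of genus one, and hence abelian. But its monodromy group contains $T$. So $Z/K_1$ is rational.

Apply Proposition \ref{simple} to the Galois closure of this cover, or Dickson's list of finite subgroups of $\PGL_2(\overline{\gf}_q)$ if that closure is rational. We find that $T$ is $\PSL_2(s)$, $\PSU_3(s)$ or $\Sz(s)$. For these groups $d(T)\ge|T|^{1/4-o(1)}$, and each $T$-class of nontrivial automorphisms has at least $|T|^{1/2-o(1)}$ elements. A point stabilizer $M_1$ of $A_1$ has order at most $|T|^{1/3+o(1)}$, and $\gamma\in A_1$ fixes a proportion $|\gamma^T\cap M_1|/|\gamma^T|$ of $\Delta$. So we may take $\epsilon\le|T|^{-1/6+o(1)}$ in Lemma \ref{product}. Since $D\ge|T|^{2/3-o(1)}$, that lemma gives $\kappa|T|\le|T|^{1/6+o(1)}$, both for $t=2$ and for $t\ge3$. This contradicts (\ref{low}).

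\emph{(4) The case $k=1$.} Alternatives (1) and (2) of Proposition \ref{simple} give (ii), (iii) and (iv). It remains to exclude alternative (3), where $\PGL_2(s)\le G\le A\le\mathrm{P\Gamma L}_2(s)$. By (E1), it suffices to find a nondiagonal $\PGL_2(s)$-orbit on $\Omega\times\Omega$ which is invariant under field automorphisms.

In case (b), $\Omega$ is the set of $2$-subsets of $\PP(\gf_s)$, and we take the orbit of $(\{0,\infty\},\{1,\infty\})$. If $b=p=3$, then $\Omega$ is the set of images of the subline $\Lambda=\PP(\gf_{s_0})$. The kernel of the trace from $\gf_s$ to $\gf_{s_0}$ contains $\gf_{s_0}$ with codimension one. So the pairs $(\Lambda,\Lambda+c)$, with $c\notin\gf_{s_0}$ of trace zero, lie in one $\PGL_2(s)$-orbit, and this orbit is invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coprime}]
We may assume $n_0\ge60$. In (ii), (iii) and (iv) the degree is divisible by $p$, so $g_Z\le1$. Let $g_Z=0$. By Dickson's list, $G$ is cyclic or dihedral, or has a nontrivial normal Sylow $p$-subgroup, or has socle $\PSL_2(s)$ with $p\mid s$. In the second case $n$ is a power of $p$ by primitivity of $A$, and in the third case $p\mid n$ by Lemma \ref{list}. In the first case $n$ is a prime $\ell$, and we obtain $x^\ell$ or $D_\ell(x,1)$. Let $g_Z=1$. The translations in $G$ form a nontrivial abelian normal subgroup $V$ of $A$. So $V$ is regular and elementary abelian of rank at most two, and $R$ is induced by the isogeny $Z\to Z/V$.
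\end{proof}

\section{Comparison with known results}

Examples for (i) and (iv) of Theorem \ref{main} are known. We now show that (ii) and (iii) also occur in arbitrarily large degree. Genera of quotients of the two curves have been computed in \cite{MZ,GKT}, but we know of no earlier exceptional rational functions with these monodromy groups.

\begin{Th}\label{families}
In each of the following cases, $Z/M\to Z/G$ is an indecomposable exceptional rational function over $\gf_p$:
\begin{enumerate}[(1)]
\item $s_0\equiv\pm2\pmod5$ is a power of $p$, $s=s_0^5$, $Z=\mathcal H_s$, $G=\PGU_3(s)$ and $M=\PGU_3(s_0)$;
\item $s_0$ is an odd power of $p=2$, $s=s_0^3$, $Z=\mathcal S_s$, $G=\Sz(s)$ and $M=\Sz(s_0)$.
\end{enumerate}
\end{Th}

\begin{proof}
The curve $Z$ is defined over $\gf_p$. The Frobenius map acts on $G$ as a field automorphism normalizing $M$, so the cover is defined over $\gf_p$. It is indecomposable because $M$ is maximal in $G$ \cite{BHR,Suzuki}.

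Put $b=5$ in (1) and $b=3$ in (2), so that $b\nmid|G|$. Over $\gf_{s_0^2}$ in (1), and over $\gf_{s_0}$ in (2), the arithmetic monodromy group is $A=G\rtimes\langle\phi\rangle$, where $\phi$ has order $b$ and $C_G(\phi)=M$. Thus $\Omega$ can be identified with the set of Sylow $b$-subgroups of $A$. An element of $\phi G$ normalizes exactly one of them, namely the one generated by its $b$-part. So (E2) holds over this field, and exceptionality over $\gf_p$ follows. A curve of genus zero over a finite field is a projective line, so it remains to prove that $g_{Z/M}=0$.

In (1), let $v^{(j)}$ denote the entrywise $s_0^j$-th power of a vector or matrix $v$, and put $\xi_j(v)=v^{\mathsf T}v^{(j)}$ for a column vector $v$. Then $Z$ is the curve $\xi_5=0$, and $\xi_3/\xi_1^{s_0^2-s_0+1}$ is an $M$-invariant function on it. Discard the finitely many points of $Z$ which satisfy $\xi_1=0$ or lie on an $\gf_{s_0^2}$-rational line. If two remaining points $v,v'$ give the same value of this function, we can scale them so that $\xi_1$, $\xi_3$ and $\xi_5$ agree on them. The matrix $P_v$ with columns $v,v^{(2)},v^{(4)}$ is invertible, and the entries of $P_v^{\mathsf T}P_v^{(1)}$ are powers of $\xi_1(v)$, $\xi_3(v)$ and $\xi_5(v)$. Hence $\gamma=P_{v'}P_v^{-1}$ satisfies $\gamma^{\mathsf T}\gamma^{(1)}=1$. So $\gamma\in\mathrm{GU}_3(s_0)$ and $\gamma v=v'$. Our function is therefore generically injective on $Z/M$, which forces $g_{Z/M}=0$.

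In (2), write $s_0=2c^2$. The character $\chi$ is faithful and rational of degree $2cs_0(s-1)$, so $\chi=\omega+\bar\omega$ by the character table \cite{Suzuki}. Away from the identity, $\chi/2$ equals $-cs_0$ on involutions, $\pm1$ on elements of order dividing $s\pm2cs_0+1$, and $0$ elsewhere. Put $t_\pm=s_0\pm2c+1$, which divides $s\mp2cs_0+1$. The group $M$ has $(s_0^2+1)(s_0-1)$ involutions, and $\frac14s_0^2(s_0-1)t_\mp(t_\pm-1)$ nonidentity elements of order dividing $t_\pm$. Therefore
$$|M|\,g_{Z/M}=cs_0(s_0^3-1)-cs_0(s_0^2+1)(s_0-1)-\tfrac14s_0^2(s_0-1)(t_+-t_-)=0 .$$
\end{proof}

\begin{example}
Take $s_0=2$ in (2). We obtain a function $R\in\gf_2(x)$ of degree $1456$ with geometric monodromy group $\Sz(8)$. This is one of the eleven degrees below $4096$, other than prime powers, which were left as candidates in \cite{DZlow}. The proof shows that $R$ is exceptional over $\gf_q$ whenever $q=2^m$ with $3\nmid m$. Write $R=a(x,1)/b(x,1)$ with coprime forms $a,b$ of degree $1456$, choose $\delta\in\gf_{q^2}\setminus\gf_q$, and put $h(x)=(a+\delta b)(\delta x+\delta^q,\,x+1)$. By Lemma \ref{criterion}, $x^rh(x^{q-1})$ permutes $\gf_{q^2}$ for every $r\equiv1456\pmod{q+1}$ prime to $q-1$.
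\end{example}

TABLE I matches the cases of Theorem \ref{main} with the literature.

\begin{table}[htp]
\centering
\caption{Infinite families in Theorem \ref{main}}
\begin{tabular}{c c c c}
\hline\hline
Case & Galois closure & Group $G$ & Examples\\
\hline
(i) & genus $0$ & cyclic or dihedral & power, R\'edei and Dickson functions\\
(i) & genus $0$ & socle $\PSL_2(s)$ & \cite{DZnew,Fan0}\\
(i) & genus $1$ & solvable & \cite{Fried,GMS,Fan1}\\
(ii) & $\mathcal H_s$ & socle $\PSU_3(s)$ & Theorem \ref{families}(1)\\
(iii) & $\mathcal S_s$ & $\Sz(s)$ & Theorem \ref{families}(2)\\
(iv) & not determined here & socle $\PSL_2(s)$ & \cite{Mu,CM,LZ,GRZ}\\
\hline\hline
\end{tabular}
\end{table}

\section{Conclusion}

We have extended the theorem of Fried, Guralnick and Saxl from polynomials to rational functions of large degree, uniformly in the finite field. If the degree is not a power of $p$ and $p\ge5$, the Galois closure is a rational, elliptic or Hermitian curve. If the degree is prime to $p$, only power maps, Dickson polynomials and elliptic isogenies occur, whatever $p$ is. By Lemma \ref{criterion}, this applies to every permutation polynomial $x^rh(x^{q-1})$ of $\gf_{q^2}$ with $q\ge4(\deg g)^4$: each indecomposable factor of the associated function $R$ has degree at most $n_0$, has degree a power of $p$, or appears in Theorem \ref{main}.

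Three questions are not settled here. We have not computed $n_0$, and the sporadic examples of \cite{GMS} show that small degrees behave differently. We have not classified the functions whose degree is a power of $p$. Finally, in case (iv) we have determined the degree and the socle of the group, but not the curve.

\begin{thebibliography}{99}
\bibitem{BHR} J.N. Bray, D.F. Holt, C.M. Roney-Dougal, The Maximal Subgroups of the Low-Dimensional Finite Classical Groups, {\em Cambridge Univ. Press}, 2013.
\bibitem{CM} S.D. Cohen, R.W. Matthews, A class of exceptional polynomials, {\em Trans. Amer. Math. Soc.}, 345(1994), 897-909.
\bibitem{DM} F. Digne, J. Michel, Fonctions $L$ des vari\'et\'es de Deligne--Lusztig et descente de Shintani, {\em M\'em. Soc. Math. France}, 20(1985).
\bibitem{DZlow} Z. Ding, M.E. Zieve, Low-degree permutation rational functions over finite fields, {\em arXiv:2010.15657}.
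\bibitem{DZnew} Z. Ding, M.E. Zieve, A new family of exceptional rational functions, {\em arXiv:2103.07955}.
\bibitem{DZquad} Z. Ding, M.E. Zieve, Determination of a class of permutation quadrinomials, {\em arXiv:2203.04216}.
\bibitem{Ennola} V. Ennola, On the characters of the finite unitary groups, {\em Ann. Acad. Sci. Fenn. Ser. A I}, 323(1963).
\bibitem{Fan0} X. Fan, Rational functions over finite fields with Galois closure of genus zero, {\em arXiv:2609.08857}.
\bibitem{Fan1} X. Fan, Rational functions with genus-one Galois closure over finite fields: structure, exceptionality, and arithmetic classification, {\em arXiv:2608.24744}.
\bibitem{Fried} M. Fried, Galois groups and complex multiplication, {\em Trans. Amer. Math. Soc.}, 235(1978), 141-163.
\bibitem{FGS} M.D. Fried, R. Guralnick, J. Saxl, Schur covers and Carlitz's conjecture, {\em Israel J. Math.}, 82(1993), 157-225.
\bibitem{GKT} M. Giulietti, G. Korchm\'aros, F. Torres, Quotient curves of the Deligne--Lusztig curve of Suzuki type, {\em arXiv:math/0206311}.
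\bibitem{Gur} R. Guralnick, Monodromy groups of coverings of curves, in: {\em Galois Groups and Fundamental Groups}, MSRI Publ. 41, 2003, 1-46.
\bibitem{GMS} R.M. Guralnick, P. M\"uller, J. Saxl, The rational function analogue of a question of Schur and exceptionality of permutation representations, {\em Mem. Amer. Math. Soc.}, 162(2003), no. 773; arXiv:math/0201069.
\bibitem{GRZ} R.M. Guralnick, J. Rosenberg, M.E. Zieve, A new family of exceptional polynomials in characteristic two, {\em Ann. of Math.}, 172(2010), 1361-1390.
\bibitem{GS} R.M. Guralnick, J. Saxl, Generation of finite almost simple groups by conjugates, {\em J. Algebra}, 268(2003), 519-571.
\bibitem{GTZ} R.M. Guralnick, T.J. Tucker, M.E. Zieve, Exceptional covers and bijections on rational points, {\em Int. Math. Res. Not.}, 2007, rnm004.
\bibitem{GZ} R.M. Guralnick, M.E. Zieve, Polynomials with PSL(2) monodromy, {\em Ann. of Math.}, 172(2010), 1315-1359.
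\bibitem{HLS} J.I. Hall, M.W. Liebeck, G.M. Seitz, Generators for finite simple groups, with applications to linear groups, {\em Quart. J. Math.}, 43(1992), 441-458.
\bibitem{HKT} J.W.P. Hirschfeld, G. Korchm\'aros, F. Torres, Algebraic Curves over a Finite Field, {\em Princeton Univ. Press}, 2008.
\bibitem{KatzG} N.M. Katz, Gauss Sums, Kloosterman Sums, and Monodromy Groups, {\em Princeton Univ. Press}, 1988.
\bibitem{KatzR} N.M. Katz, Rigid Local Systems, {\em Princeton Univ. Press}, 1996.
\bibitem{LaS} V. Landazuri, G.M. Seitz, On the minimal degrees of projective representations of the finite Chevalley groups, {\em J. Algebra}, 32(1974), 418-443.
\bibitem{LZ} H.W. Lenstra, M. Zieve, A family of exceptional polynomials in characteristic three, in: {\em Finite Fields and Applications}, Cambridge Univ. Press, 1996, 209-218.
\bibitem{LQW} K. Li, L. Qu, Q. Wang, New constructions of permutation polynomials of the form $x^rh(x^{q-1})$ over $\gf_{q^2}$, {\em Des. Codes Cryptogr.}, 86(2018), 2379-2405.
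\bibitem{LPS} M.W. Liebeck, C.E. Praeger, J. Saxl, On the O'Nan--Scott theorem for finite primitive permutation groups, {\em J. Austral. Math. Soc.}, 44(1988), 389-396.
\bibitem{LS} M.W. Liebeck, J. Saxl, Minimal degrees of primitive permutation groups, with an application to monodromy groups of covers of Riemann surfaces, {\em Proc. London Math. Soc.}, 63(1991), 266-314.
\bibitem{MZ} M. Montanucci, G. Zini, Quotients of the Hermitian curve from subgroups of $\mathrm{PGU}(3,q)$ without fixed points or triangles, {\em arXiv:1804.03398}.
\bibitem{Mu} P. M\"uller, New examples of exceptional polynomials, {\em Contemp. Math.}, 168(1994), 245-249.
\bibitem{Ray} M. Raynaud, Caract\'eristique d'Euler--Poincar\'e d'un faisceau et cohomologie des vari\'et\'es ab\'eliennes, {\em S\'eminaire Bourbaki}, Exp. 286, 1965.
\bibitem{Rowley} P. Rowley, Finite groups admitting a fixed-point-free automorphism group, {\em J. Algebra}, 174(1995), 724-727.
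\bibitem{Serre} J.-P. Serre, Local Fields, {\em Springer}, 1979.
\bibitem{SF} W.A. Simpson, J.S. Frame, The character tables for $SL(3,q)$, $SU(3,q^2)$, $PSL(3,q)$, $PSU(3,q^2)$, {\em Canad. J. Math.}, 25(1973), 486-494.
\bibitem{Sti} H. Stichtenoth, \"Uber die Automorphismengruppe eines algebraischen Funktionenk\"orpers von Primzahlcharakteristik I, {\em Arch. Math.}, 24(1973), 527-544.
\bibitem{Suzuki} M. Suzuki, On a class of doubly transitive groups, {\em Ann. of Math.}, 75(1962), 105-145.
\bibitem{TF} Z. Tang, X. Fan, Shifted dihedral isogeny quotients and the classification of exceptional rational functions of degree five, {\em arXiv:2607.05075}.
\bibitem{Ward} H.N. Ward, On Ree's series of simple groups, {\em Trans. Amer. Math. Soc.}, 121(1966), 62-89.
\bibitem{Zieve} M.E. Zieve, Permutation polynomials on $\gf_q$ induced from R\'edei function bijections on subgroups of $\gf_q^*$, {\em arXiv:1310.0776}.
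\end{thebibliography}
\end{document}
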